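\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\def\pr{\partial}\def\ep{\varepsilon}\def\de{\delta}\def\ga{\gamma}
\def\ka{\kappa}\def\a{\alpha}\def\b{\beta}\def\les{\lesssim}
\def\CC{\mathcal C}\def\II{\mathcal I}\def\EE{\mathcal E}\def\NN{\mathcal N}
\def\DD{\mathcal D}\def\GG{\mathcal G}\def\XX{\mathcal X}\def\MM{\mathcal M}
\def\bH{\mathbf H}\def\bA{\mathbf A}\def\gb{\bar g}\def\ub{{\underline u}}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sdiv}{div}
\title{Discretely self-similar naked singularities\\ for the Einstein vacuum equations}
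\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In 1993, Choptuik, and then Abrahams and Evans in vacuum, observed numerically that gravitational collapse can repeat itself on a geometric sequence of scales. In 2019 and 2022, Rodnianski and Shlapentokh-Rothman constructed vacuum naked singularities modelled on a continuous self-similarity. In this paper, we construct discretely self-similar naked singularities for the vacuum equations in $3+1$ dimensions, with any prescribed period. They develop from complete asymptotically flat Cauchy data on $\mathbb R^3$, which are $C^{1,\a}$ like the data of the earlier vacuum examples. They have no continuous self-similarity, and they are maximal among developments with a $C^1$ metric.
\end{abstract}

\section{Introduction}
\subsection{Einstein vacuum equations and naked singularities}
We study four-dimensional spacetimes $(\MM,g)$ satisfying
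\begin{equation}
\Ric(g)=0 .
\end{equation}
Cauchy data consist of a Riemannian metric $g_0$ and a symmetric tensor $k_0$ on a $3$--manifold $\Sigma$, subject to the constraint equations. We call them \emph{asymptotically flat} if, outside a compact set, $(g_0)_{ij}-\de_{ij}=O(r^{-3/4})$ and $k_0=O(r^{-7/4})$, with the corresponding decay of derivatives.

Penrose's weak cosmic censorship conjecture \cite{Pen} asserts that generic data do not develop singularities visible from infinity. We use the following notion of visibility, see \cite{Chr99,RSR}.

\begin{df}\label{dfnaked}
A development of asymptotically flat data has \emph{incomplete future null infinity} if it contains an asymptotically flat outgoing null hypersurface, with complete affine generators $L'$, which has the following property. The ingoing null normal geodesics issued from sections arbitrarily far along it, with initial velocity $\underline L'$ normalized by $g(L',\underline L')=-1$, have uniformly bounded affine length. A maximal development of this kind is called a \emph{naked singularity}.
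\end{df}

A spacetime is \emph{discretely self-similar} with period $\Delta>0$ if it carries a map $\Phi$ with $\Phi^*g=e^{-2\Delta}g$. It is \emph{continuously self-similar} if it carries a vector field $K$ with $\mathcal L_Kg=2g$.

\subsection{Previous works on naked singularities}
In 1994, Christodoulou \cite{Chr94} constructed continuously self-similar naked singularities for the spherically symmetric Einstein-scalar field system. The derivative of the scalar field is only H\"older continuous across the past cone of the singularity. The stability of these solutions is studied by Zheng and Singh \cite{Zh1,SZ}, and charged examples are constructed by Zheng \cite{Zh2}. Guo, Had\v zi\'c and Jang \cite{GHJ} constructed continuously self-similar examples for the Einstein-Euler system. The vacuum examples of \cite{RSR,SR} are recalled in Section \ref{ssecRSR}.

Discrete self-similarity was discovered numerically, by Choptuik \cite{Cho} for the scalar field and by Abrahams and Evans \cite{AE} for gravitational waves. Later vacuum simulations \cite{LK,Bau} find approximate echoing for some families of data, but no universal solution. The rigorous results known to us concern the spherically symmetric scalar field. Reiterer and Trubowitz \cite{RT} gave a computer-assisted construction of Choptuik's solution in a neighbourhood of the past of the singularity. Cicortas and Kehle \cite{CK} constructed the exterior regions of naked singularities which are discretely self-similar along the past cone. They point out that no complete discretely self-similar naked singularity had been constructed.

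\subsection{Vacuum naked singularities in \texorpdfstring{\cite{RSR,SR}}{earlier work}}\label{ssecRSR}
\begin{thm}[Rodnianski and Shlapentokh-Rothman \cite{RSR,SR}]\label{thmRSR}
For every large $N$ there is a vacuum spacetime, developing from a complete asymptotically flat outgoing cone, with incomplete future null infinity. The metric is $C^N$ away from the past cone of the singularity, and $C^{1,\a}$ across it for some $\a>0$. The interior of the past cone is continuously self-similar.
\end{thm}

The self-similarity in Theorem \ref{thmRSR} is twisted: $K$ is spacelike on part of the past cone. The interior is obtained by solving equations of mixed elliptic-hyperbolic type on the quotient by $K$. This reduction is not available for a discrete symmetry.

\subsection{Rough version of the main theorem}
A precise form of the following result is given in Theorem \ref{main}.

\begin{thm}[Main theorem (first version)]
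For every $\Delta>0$ there are complete asymptotically flat vacuum data on $\mathbb R^3$, of class $C^{1,\a}$ and as regular as desired away from one sphere, whose maximal development is a naked singularity with the following properties:
\begin{itemize}
\item Near the singularity, it is exactly discretely self-similar with minimal period $\Delta$. In particular, it is not continuously self-similar.
\item The centre is a regular timelike geodesic of finite length, which has no future endpoint in any strongly causal extension with a $C^1$ metric.
\end{itemize}
\end{thm}

\begin{rk}
The solutions are parametrized by an open set of even periodic tensors on $\mathbb R\times\mathbb S^2$, multiplied by a small amplitude $\ep$. The exponent $\a$ is of order $\ep^2$. We do not claim that the data are smooth, or that the solutions are the critical solutions seen numerically. We make no statement about genericity.
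\end{rk}

\begin{rk}
We prescribe a periodic shear on the past cone, as is done for the scalar field in \cite{CK}, and solve away from the cone on both sides in one generalized wave gauge. The estimates allow the transversal derivative of the metric to blow up at the cone like a small negative power of the distance. They close because this power is chosen proportional to the boost weight of each component. This is a form of the weak null structure of Lindblad and Rodnianski \cite{LR}, and our multiplier is a ghost weight in the sense of Alinhac \cite{Al}. The exterior solution is a perturbation of the odd reflection of the interior one.

The H\"older regularity is recovered at the end from a transport equation, which is damped by the energy flux through the cone. This mechanism is due to \cite{Chr94,RSR}. The passage to null infinity uses the solution operators of Mao and Tao \cite{MT} and the exterior stability theorem of Shen \cite{Shen}. The use of holonomy to prove inextendibility is due to Sbierski \cite{Sb}.
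\end{rk}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{secpre} sets up the geometry, the free data and the gauge.
\item Section \ref{secmain} states the main theorem and deduces it from four intermediate results.
\item Section \ref{secboot} analyses the nonlinear terms, and Section \ref{sechyp} proves the energy estimates.
\item Sections \ref{secint} and \ref{secext} construct the solution inside and outside the past cone.
\item Section \ref{sectrans} proves the $C^{1,\a}$ regularity across the cone.
\item Section \ref{secglob} makes the solution asymptotically flat and continues it to null infinity.
\end{itemize}

\section{Preliminaries}\label{secpre}
\subsection{Geometry set-up}
Let $(t,x)$ be Cartesian coordinates on $\mathbb R^{1+3}$, with origin $O$ and Minkowski metric $m$. We set
\[
r=|x|,\qquad \theta=x/r,\qquad v=t+r,\qquad y=v/r,\qquad \tau=\log r,
\]
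and define the past cone, its interior, its exterior and a neighbourhood of it by
\[
\CC=\{y=0\},\qquad \II=\{v<0\},\qquad \EE=\{0<y\le \tfrac54\},\qquad \NN=\{|y|\le\tfrac12\}.
\]
None of these sets contains $O$. Their union $\DD$ contains $\Sigma_0:=\{t=0\}\setminus\{O\}$. The scale $s$ and the relative distance $\rho$ to $\CC$ are
\[
s=-t\ \text{ in }\II,\qquad s=\tfrac r2-t\ \text{ in }\EE,\qquad \rho=|v|/s .
\]
Thus $s\simeq|t|+r$, and $\rho\simeq|y|$ in $\NN$. We also use the truncated regions $\II_T=\II\cap\{s\le T\}$ and $\EE_Y=\{0<y\le Y\}$. We fix an even cutoff $\chi$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$.

Let $\Phi(t,x)=e^{-\Delta}(t,x)$. A tensor is \emph{periodic} if its Cartesian components are $\Phi$--invariant. For a metric this means $\Phi^*g=e^{-2\Delta}g$. A tensor is \emph{even} if it is invariant under $x\mapsto-x$.

In the coordinates $(v,r,\theta^A)$ we have $\pr_v=\pr_t$ and
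\[
m=-dv^2+dv\otimes dr+dr\otimes dv+r^2\mathring\ga ,
\]
where $\mathring\ga$ is the round metric. We write $L=m^{-1}dv$ for the coordinate field $\pr_r$ of this system. The symbol $\pr$ denotes Cartesian derivatives, and $\bar\pr\phi:=d\phi-(\pr_t\phi)\,dv$.

The letter $Z$ stands for the scaling field $S$ and the six Lorentz fields. They act on Cartesian components, and they span the homogeneous vector fields on $\DD$ tangent to $\CC$. In $\NN$,
\begin{equation}\label{span}
\pr_\a=(\pr_\a v)\pr_t+s^{-1}\textstyle\sum c\,Z,\qquad v\pr_t=\sum c\,Z,\qquad |Z\phi|\les\rho|s\pr\phi|+|s\bar\pr\phi| ,
\end{equation}
where $c$ denotes smooth functions homogeneous of degree $0$. Outside $\NN$ we have $s\pr_\a=\sum c\,Z$.

\subsection{Null structure equations}
Let $\ga(\tau)$ be a family of metrics on $\mathbb S^2$ with the same area form as $\mathring\ga$, and let a dot denote $\pr_\tau$. On symmetric $2$--tensors we use the derivative
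\[
D_\tau z=\dot z-\tfrac12(\dot\ga\ga^{-1}z+z\ga^{-1}\dot\ga),
\]
which is compatible with $\ga$.

\begin{lem}\label{null}
Let $g$ be a metric near $\CC$ such that, on $\CC$, we have $g=m+r^2(\ga-\mathring\ga)$ and
\[
\pr_vg_{v\mu}=0,\qquad \pr_vg_{rr}=-\frac{2\ka}r,\qquad \pr_vg_{rA}=-2\zeta_A,\qquad \pr_vg_{AB}=r\big((\vartheta-1)\ga+z\big)_{AB},
\]
with $\tr_\ga z=0$. Then, on $\CC$,
\begin{align}
r^2\Ric_{rr}&=2\ka-\tfrac14|\dot\ga|_\ga^2,\label{n1}\\
r\Ric_{rA}&=\big(\dot\zeta+2\zeta-d\ka+\tfrac12\sdiv_\ga\dot\ga\big)_A,\label{n2}\\
\tfrac12\ga^{AB}\Ric_{AB}&=-\dot\vartheta-(1+\ka)\vartheta+K_\ga-\sdiv_\ga\zeta-|\zeta|_\ga^2,\label{n3}\\
\widehat{\Ric}_{AB}&=-(D_\tau z+\ka z)_{AB}+\Lambda_{AB}.\label{n4}
\end{align}
Here $K_\ga$ is the Gauss curvature, a hat denotes the traceless part, and $\Lambda$ depends only on $\ga,\ka,\zeta,\vartheta$ and their derivatives along $\CC$.
\end{lem}

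\begin{proof}
We have $\nabla_LL=\ka r^{-1}L$ and $\zeta_A=g(\nabla_AL,\pr_v)$. The second fundamental forms of the spheres with respect to the null normals $L$ and $\pr_v+\frac12L$ are
\[
\Theta=r\ga+\tfrac r2\dot\ga,\qquad \underline\Theta=\tfrac r2\big((\vartheta-1)\ga+z\big)+\tfrac12\Theta .
\]
The four identities are the Raychaudhuri equation, the Damour--Navier--Stokes equation, and the trace and traceless parts of the transport equation for $\underline\Theta$, see \cite[Section 6]{GJ}.
\end{proof}

\subsection{Free data and the background metric}
\begin{df}\label{adm}
A smooth, $\Delta$--periodic family $\psi(\tau)$ of even, $\mathring\ga$--traceless symmetric $2$--tensors on $\mathbb S^2$ is \emph{admissible} if:
\begin{enumerate}
\item $\int_0^\Delta|\dot\psi|^2(\tau,\theta)\,d\tau>0$ for every $\theta$.
\item On $(\mathbb R/\Delta\mathbb Z)\times\mathbb S^2$, the function $|\dot\psi|^2$ attains its maximum only at one pair $(\tau_0,\pm\theta_0)$, and this maximum is nondegenerate.
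\end{enumerate}
\end{df}

These are open conditions. For an example, let $\sigma_1,\dots,\sigma_5$ be the tangential traceless parts of a basis of the constant traceless symmetric $3\times3$ matrices. Let $\sigma_0$ be an even traceless tensor whose norm is maximal only at $\pm\theta_0$, nondegenerately. With $\nu=2\pi/\Delta$ and $c>0$ small, take
\[
\dot\psi=(\cos\nu\tau+\cos2\nu\tau)\sigma_0+c\sum_{i=1}^5\cos\big((i+2)\nu\tau\big)\sigma_i .
\]

We fix an admissible $\psi$ and set
\[
\ga=\mathring\ga\exp(\ep\mathring\ga^{-1}\psi),\qquad \ka=\tfrac18|\dot\ga|^2_\ga,\qquad \bar\ka=\min_\theta\frac1\Delta\int_0^\Delta\ka\,d\tau .
\]
Since $8\ep^{-2}\ka=|\dot\psi|^2+O(\ep)$ in $C^2$, we have $\bar\ka\simeq\ep^2$, and $\ka$ inherits property 2 of Definition \ref{adm}.

Setting the right sides of \eqref{n2} and \eqref{n3} to zero gives two damped linear ordinary differential equations, first for $\zeta$ and then for $\vartheta$. Let $\zeta,\vartheta$ be their unique periodic solutions. Then $\zeta$ and $\vartheta-1$ are $O(\ep)$ with all derivatives. The \emph{background metric} is
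\begin{equation}\label{back}
\gb=m+\chi(y)\Big\{r^2(\ga-\mathring\ga)+v\Big[-\frac{2\ka}r\,dr^2-2(dr\otimes\zeta+\zeta\otimes dr)+r(\vartheta-1)\ga\Big]\Big\}.
\end{equation}
It is smooth, periodic and even, and it satisfies
\begin{equation}\label{backprop}
|\pr^I(\gb-m)|\les_I\ep s^{-|I|},\qquad (\gb-m)(L,\cdot)=0\ \text{ and }\ \Ric(\gb)(L,L)=0\ \text{ on }\CC .
\end{equation}

\subsection{Reduced equations}
Let $W^\mu(g)=g^{\a\b}\Gamma^\mu_{\a\b}=-\Box_gx^\mu$ in Cartesian coordinates, and let $E=W(\gb)$. Our gauge is $W(g)=E$, and the reduced operator is $\GG(g)=\Ric(g)-\frac12\mathcal L_{W(g)-E}\,g$. It has the well-known form
\begin{equation}\label{red}
-2\GG(g)=g^{\a\b}\pr_\a\pr_\b g+g^{-1}*g^{-1}*\pr g*\pr g-\mathcal L_Eg ,
\end{equation}
where $*$ denotes a linear combination of contractions. If $\GG(g)=0$, the Bianchi identity shows that $U=g(W(g)-E,\cdot)$ satisfies
\begin{equation}\label{prop}
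\nabla^\a\nabla_\a U_\mu+\Ric_\mu{}^\nu U_\nu=0 .
\end{equation}
Finally, if $g$ is $C^1$ and equals $\gb$ on $\CC$, and $p=\pr_t(g-\gb)$, then
\begin{equation}\label{Wcone}
\gb(W(g)-E,\cdot)=p(L,\cdot)-\tfrac12(\tr_{\gb}p)\,dv\qquad\text{on }\CC .
\end{equation}

\section{Main theorem}\label{secmain}
From now on we fix $\Delta$, $\psi$ and $N\ge20$, and we set
\[
n=N+40,\qquad \de=\tfrac1{100},\qquad \ep_1=\ep^{2/3}.
\]
Implicit constants depend on $\Delta,\psi,N$. They do not depend on $\ep$ unless we say so.

\subsection{Fundamental norms}
\subsubsection{Scalar norms}
On a region $\mathcal R$ equal to $\II$, $\II_T$, $\EE$ or $\EE_Y$, we define
\[
\|f\|_{H^k_a}^2=\sup_{T'>0}\sum_{|I|\le k}\int_{\mathcal R\cap\{T'/2\le s\le T'\}}\rho^{-2a}|Z^If|^2\,\frac{dt\,dx}{\rho s^4},\qquad
\|f\|_{C^k_a}=\sum_{|I|\le k}\sup_{\mathcal R}\rho^{-a}|Z^If| ,
\]
and $A^k_a=H^k_a+C^k_a$. We write $f=O_k(\ep\rho^a)$ for $\|f\|_{C_a^k}\les\ep$. Near $\CC$, these are weighted Sobolev and $C^k$ norms in the variables $(\log\rho,\log s,\theta)$. Hence, uniformly in $T$ and $Y$,
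\begin{equation}\label{sob}
H^k_a\subset C^{k-3}_a,\qquad C^k_a\subset H^k_b\ \ (b<a),\qquad A^k_a\cdot H^k_b\subset H^k_{a+b},\quad A^k_a\cdot A^k_b\subset A^k_{a+b}\ \ (k\ge6).
\end{equation}
Hardy's inequality on the level sets of $s$, starting from $\CC$, gives
\begin{equation}\label{hardy}
\|f\|_{H^k_{a+1}}\les\|s\pr f\|_{H^k_a}\qquad\text{if }a>-1\text{ and the left side is finite.}
\end{equation}
The energy norm is
\[
\|\phi\|_{X^k_a}=\|\phi\|_{H^k_{a+1}}+\|Z\phi\|_{H^k_{a+1/2}}+\|s\pr\phi\|_{H^k_a}.
\]

\subsubsection{Graded norms}
\begin{df}
We assign \emph{level} $0$ to $L$, level $1$ to the angular fields $\pr_i-\theta_i\theta^j\pr_j$, and level $2$ to $\pr_t$. The Cartesian components of these fields depend only on $\theta$. Let $F$ be a covariant tensor of rank $p$. For $j<2p$, let $F_{(j)}$ be the collection of functions $\chi(y)F(X_1,\dots,X_p)$, where the $X_i$ are fields of this list whose levels add up to $j$. Let $F_{(2p)}$ be the collection of all Cartesian components of $F$. We set
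\[
\|F\|_{\bH^k_a}=\sum_{j=0}^{2p}\|F_{(j)}\|_{H^k_{a-j\de}},\qquad
\|F\|_{\XX^k_a}=\|F\|_{\bH^k_{a+1}}+\|s\pr_tF\|_{\bH^k_a}+\|ZF\|_{H^k_{a+1/3}},
\]
and we define $\bA^k_a$ from $A^k_a$ in the same way as $\bH^k_a$.
\end{df}

Thus each unit of level allows a loss of $\rho^{-\de}$. Regarding $\pr F$ as a tensor of rank $p+1$, we obtain from \eqref{span}
\begin{equation}\label{dF}
\|s\pr F\|_{\bH^k_{a+2\de}}\les\|F\|_{\XX^k_a}.
\end{equation}

\subsection{Statement of the main theorem}
By a \emph{$C^1$ development} of $\Sigma$ we mean a strongly causal spacetime with $C^1$ metric and past boundary $\Sigma$, in which $\Sigma$ is a Cauchy hypersurface and the causal past of each point is compact.

\begin{thm}[Main theorem]\label{main}
Let $\Delta>0$, $N\ge20$, let $\psi$ be admissible, and let $\ep>0$ be small enough. There is a spacetime $(\MM,g)$, with past boundary $\Sigma\simeq\mathbb R^3$, which has the following properties for every $0<\a<\bar\ka$:
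\begin{enumerate}
\item The metric is $C^{1,\a}$, and $C^N$ away from a null hypersurface $\CC$ on which it induces $r^2\ga$. It satisfies $\Ric(g)=0$, classically away from $\CC$ and in the sense of distributions everywhere.
\item $\Sigma$ is a complete, spacelike, asymptotically flat Cauchy hypersurface. It meets $\CC$ in one sphere.
\item $\CC$ is the boundary of the past of a timelike geodesic $\Gamma$ of finite length. This geodesic has no future endpoint in any strongly causal extension with $C^1$ metric. No $C^1$ development of $\Sigma$ contains $\MM$ as a proper subset.
\item There are a ball in $\Sigma$, whose domain of dependence $\mathcal U$ contains $\Gamma\cup\CC$, and an embedding $\Phi:\mathcal U\to\mathcal U$ with $\Phi^*g=e^{-2\Delta}g$. Every homothety that maps some $\CC\cap\{r<r_0\}$ into $\CC$ has ratio in $e^{\Delta\mathbb Z}$.
\item Future null infinity is incomplete.
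\end{enumerate}
\end{thm}

\subsection{Main intermediate results}
\begin{thm}\label{M1}
There is a periodic even metric $g$ on $\II$ with $\Ric(g)=0$, $W(g)=E$ and $\|g-\gb\|_{\XX^n_0}\les\ep$.
\end{thm}

\begin{thm}\label{M2}
There is a periodic metric $g$ on $\EE$ with $\Ric(g)=0$, $W(g)=E$ and $\|g-\gb\|_{\XX^{n-15}_0}\les\ep$.
\end{thm}

Theorems \ref{M1} and \ref{M2} are proved in Sections \ref{secint} and \ref{secext}, by means of the energy estimates of Section \ref{sechyp}. Together they define a continuous metric on $\DD$.

\begin{thm}\label{M3}
After a change of coordinates supported in $\NN$, this metric is still periodic, is even in $\II$, and satisfies $|g-\gb|\les\ep\rho^{1-4\de}$ and $|g(L,L)|\les\ep\rho$. Moreover, there is a smooth periodic tensor $z_0(\tau,\theta)$ on $\mathbb S^2$ such that, for $|y|\le\frac14$ and $\a<\bar\ka$,
\begin{equation}\label{normal}
g=\gb+v\,r\,z_0+O_N(\rho^{1+\a}).
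\end{equation}
The constant in \eqref{normal} may depend on $\ep$ and $\a$.
\end{thm}

Theorem \ref{M3} is proved in Section \ref{sectrans}, by integrating a transport equation towards $\CC$.

\begin{thm}\label{M4}
There are asymptotically flat vacuum data on $\Sigma_0$, equal for $r\le1$ to the data induced by $g$, whose maximal future development $\MM^+$ is $C^N$ and has the following properties.
\begin{enumerate}
\item $\MM^+$ is covered by a double null foliation $0<-u\le\ub<\infty$. On $\Sigma_0$ we have $-u=\ub=w$, where $w\simeq r$ is the area radius of the coordinate spheres.
\item The outgoing cones $\{u=u_0\}$ are complete. The ingoing null normal geodesics issued from $\{u=u_0\}$, normalized as in Definition \ref{dfnaked} with $L'=-\nabla u$, have affine length at most $2|u_0|$.
\end{enumerate}
\end{thm}

Theorem \ref{M4} is proved in Section \ref{secglob}.

\subsection{Proof of the main theorem}
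\textbf{Step 1: The spacetime.} Let $f(r)\ge0$ be smooth and nonincreasing, constant and positive near $0$, zero for $r\ge\frac12$, with $|f'|\le\frac12$. We set
\[
\MM^-=\{-f(r)\le t\le0\}\setminus\{O\},\qquad \Sigma=\{t=-f(r)\},\qquad\Gamma=\MM^-\cap\{x=0\},
\]
and we glue $\MM^-$ to $\MM^+$ along $\Sigma_0$ to obtain $\MM$. By local uniqueness, $\MM^+$ is isometric to $\DD\cap\{t\ge0\}$ near $\Sigma_0\cap\{r<1\}$. Hence the gluing is $C^N$.

The remainder in \eqref{normal} has first derivatives $O(\rho^\a)$ and second derivatives $O(\rho^{\a-1})$. Thus $g\in C^{1,\a}\cap W^{2,1}_{\rm loc}$, and property 1 follows. Since $|g-m|\les\ep$, the hypersurface $\Sigma$ is spacelike and complete, and every past inextendible causal curve ends on it. This gives property 2. Property 5 is contained in Theorem \ref{M4}.

\medskip\noindent\textbf{Step 2: Self-similarity.} Let $\mathcal U$ be the domain of dependence of $\Sigma\cap\{r<1\}$. The dilation $\Phi$ maps $\mathcal U\cap\MM^-$ into itself. The set $\mathcal U\cap\MM^+$ is the maximal future development of $\Sigma_0\cap\{r<1\}$, where the data are periodic. By uniqueness of maximal developments \cite{CBG}, $\Phi$ extends to it.

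Let $\Psi$ be a homothety of ratio $\mu$ as in property 4. The function $\ka=2|\hat\Theta|^2/(\tr\Theta)^2$ on $\CC$ does not depend on the normalization of $L$ or on the scale of $g$. Hence $\Psi$ preserves $\ka$ and sends maximum points to maximum points. At such a point, $-\operatorname{Hess}\ka$ is positive definite on $T\CC$. The trace of $r^2\ga$ with respect to it is a positive number, which $\Psi$ multiplies by $\mu^2$. The maximum points are $(\tau_0+j\Delta,\pm\theta_0)$, and there this number equals $ce^{2j\Delta}$ with $c$ independent of $j$ and of the sign. Therefore $\mu\in e^{\Delta\mathbb Z}$, and property 4 holds.

\medskip\noindent\textbf{Step 3: The singularity.} The axis $\Gamma$ is the fixed point set of an isometry, so it is a geodesic. It is timelike and has finite length. In $\NN$ we have $S=rL+v\pr_t$, so that
\[
g(S,S)=r^2\big(2y-y^2+O(\ep|y|)\big).
\]
Hence $-S$ is future timelike throughout $\II$. Tilting $\mp S$ slightly towards the axis, we see that each point of $\II$ lies on a timelike curve which begins and ends on the axis. Timelike curves cross $\CC$ only in the direction of increasing $v$. Thus $\CC$ bounds the past of $\Gamma$.

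The metric is not flat in $\II$. Indeed, by \eqref{normal} the curvature components $R_{rArB}$ are continuous up to $\CC$. There their traceless part is $-\nabla_L\hat\Theta-(2-\ka)r^{-1}\hat\Theta$. If it vanished, then $r^2|\hat\Theta|\exp(-\int\ka\,d\tau)$ would be constant on each generator. This is impossible, since $r|\hat\Theta|=\sqrt{2\ka}$ is periodic and not identically zero, and $\ka<1$.

Varying a timelike curve near a point of nonzero curvature, we obtain two piecewise smooth timelike curves with the same endpoints $p_1,p_2\in\Gamma$ and with different parallel transports. Let $\Pi_j$ be the holonomy of the image of this loop under $\Phi^j$. A parallel orthonormal frame along $\Gamma$ containing the tangent vector is mapped by $\Phi$ to a multiple of another such frame, and two such frames differ by an element of $O(3)$. So in a fixed frame of this kind, the Euclidean norm $|\Pi_j-\mathrm{Id}|$ is a positive constant.

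Suppose that $\Gamma$ has a future endpoint $q$ in a strongly causal $C^1$ extension. Since $\Phi^jp_1$ and $\Phi^jp_2$ tend to $q$, the loops shrink to $q$. They consist of two causal curves, so their lengths in a chart at $q$ tend to zero. The Christoffel symbols are bounded in this chart. Hence the parallel frame converges at $q$ and $\Pi_j\to\mathrm{Id}$, which is a contradiction.

\medskip\noindent\textbf{Step 4: Maximality.} Suppose that a $C^1$ development of $\Sigma$ contains $\MM$ properly. Then some causal curve $c$ from $\Sigma$ leaves $\MM$ for the first time at a point $p$. The past of $c$ in $\MM$ lies in the compact set $J^-(p)$.

If $c$ stays in $\MM^-$, it converges to $O$ in the coordinates $(t,x)$. Otherwise it enters $\MM^+$. There $\ub$ is bounded on $c$, because $J^-(p)\cap\Sigma$ is compact. Since $c$ is inextendible in $\MM$, it follows that $u\to0$ along $c$. In both cases the past of $c$ contains points of $\MM^-$ converging to $O$, and so it contains $\Gamma$. Then $\Gamma\subset J^-(p)$ has a future endpoint, contrary to Step 3. This proves property 3 and completes the proof of Theorem \ref{main}.\qed

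\section{Bootstrap assumptions and first consequences}\label{secboot}
In Sections \ref{secboot} and \ref{sechyp}, we use only the properties \eqref{backprop} of $\gb$.

\begin{df}
Let $6\le k\le n$. A metric $g$ is \emph{$k$--controlled} on a region if $\|g-\gb\|_{\XX^k_0}\le\ep_1$ there.
\end{df}

\subsection{First consequences of the bootstrap assumptions}
\begin{lem}\label{first}
Let $g$ be $k$--controlled and $H=g^{-1}-m^{-1}$. In items 1 and 2, all norms are $O(\ep_1)$.
\begin{enumerate}
\item We have $H,ZH\in A^k_0$ and $s\pr H\in A^k_{-4\de}$. In $\NN$,
\[
H(dv,\cdot)\in A^k_{3/4},\qquad H(dv,dv)\in A^k_1,\qquad s\pr_tH(dv,dv)\in A^k_0 .
\]
\item We have $s\pr g\in\bA^k_{2\de}$ and $s^2\pr^2g\in\bA^{k-1}_{4\de-1}$.
\item We have $\bA^k_a\otimes\bH^k_b\subset\bH^k_{a+b}$, and contraction with $g^{-1}$ is bounded from $\bH^k_a$ to $\bH^k_{a-2\de}$.
\end{enumerate}
\end{lem}

\begin{proof}
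Let $h=g-m$. By \eqref{backprop} and the definition of $\XX_0^k$,
\[
h,Zh\in A^k_0,\qquad s\pr_th\in\bA^k_0,\qquad h(L,\cdot)\in A^k_{1-2\de},\qquad h(L,L)\in A^k_1 .
\]
Item 1 follows from \eqref{sob}, from $m^{-1}dv=L$, and from
\[
H=-m^{-1}hg^{-1}=-m^{-1}hm^{-1}+m^{-1}hg^{-1}hm^{-1}.
\]

In item 2, the part $s\pr(g-\gb)$ is covered by \eqref{dF}. The components of $s\pr\gb$ are $O_k(\ep)$, which is enough for levels at least $2$. Those of level at most $1$ vanish on $\CC$, because $(\gb-m)(L,\cdot)$ does and the derivative is tangential. They are therefore $O_k(\ep\rho)$. Next, $v\pr_t$ commutes with taking components, so \eqref{span} gives $s^2\pr_t^2h\in\bA^{k-1}_{-1}$. The two fields $\pr_t$ add $4$ to the level, as required. The other second derivatives contain a tangential derivative and lie in $A^{k-1}_{-4\de}\subset A^{k-1}_{4\de-1}$.

The product rule in item 3 follows from \eqref{sob}. For the contraction, write $g^{-1}=\sum g^{XX'}X\otimes X'$ near $\CC$ in terms of the graded fields. If the levels of $X$ and $X'$ add up to at most $2$, we use $g^{XX'}\in A_0^k$ and lose at most $\rho^{-2\de}$. Otherwise $g^{XX'}$ is a component of $H(dv,\cdot)$. It then lies in $A^k_{3/4}$, which more than compensates a loss of $\rho^{-4\de}$.
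\end{proof}

\subsection{Main equations in schematic form}
\begin{prop}\label{schem}
Let $g$ be $(k+1)$--controlled and let $g'=g+e$ be $k$--controlled. Then
\begin{equation}\label{diff}
\big\|s^2\big(g'^{\a\b}\pr_\a\pr_\b e+2\GG(g')-2\GG(g)\big)\big\|_{\bH^k_a}\les\ep_1\|e\|_{\XX^k_a}.
\end{equation}
If moreover $W(g')=W(g)$, then
\begin{equation}\label{level0}
\|s\pr_te_{(0)}\|_{H^k_0}\les\|e\|_{X^k_{-4\de}} .
\end{equation}
\end{prop}

\begin{proof}
We use \eqref{red} and $g'^{-1}-g^{-1}=-g'^{-1}eg^{-1}$. Let $\mathsf g$ stand for $g$ or $g'$. By \eqref{dF} and Lemma \ref{first}, the terms to be estimated belong, after multiplication by $s^2$, to $\bH^k_b$ with the following values of $b$:
\[
\begin{array}{ll}
\mathsf g^{-1}*\mathsf g^{-1}*\pr\mathsf g*\pr e:& b=2\de+(a+2\de)-4\de=a,\\[2pt]
\mathsf g^{-1}*\mathsf g^{-1}*\pr^2g*e:& b=(4\de-1)+(a+1)-4\de=a,\\[2pt]
\mathsf g^{-1}*\mathsf g^{-1}*\mathsf g^{-1}*\pr\mathsf g*\pr\mathsf g*e:\quad& b=4\de+(a+1)-6\de>a .
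\end{array}
\]
Each contains a factor of norm $O(\ep_1)$. In the remaining term $\mathcal L_Ee$, the part $E(v)\pr_te$ preserves levels and the other parts lie in $H^k_{a+1/3}$. Since $sE=O(\ep)$ with all derivatives, \eqref{diff} follows.

Let $\xi=g'^{-1}dv$, so that $\xi-L\in A^k_{3/4}$ in $\NN$. By \eqref{span},
\[
\big(W(g')-W(g)\big)(v)=\pr_te(\xi,\xi)-\tfrac12\,\xi(v)\tr_{g'}\pr_te+A_0^k\cdot s^{-1}Ze+A_0^k\cdot e\,\pr g .
\]
After multiplication by $s$, the right side equals $s\pr_te(L,L)$ up to an error whose $H^k_{1/2-4\de}$ norm is $O(\|e\|_{X^k_{-4\de}})$. This proves \eqref{level0}.
\end{proof}

\section{Hyperbolic estimates}\label{sechyp}
\subsection{Estimates for scalar equations}
\begin{prop}\label{scalar}
Let $g$ be $k$--controlled, $P=g^{\a\b}\pr_\a\pr_\b$, and $s^\sigma\phi\in H^{k+2}_{a+1}$. Assume that we are in one of the following cases:
\begin{enumerate}
\item The region is $\II_T$, $\sigma=0$ and $-4\de\le a\le-\de$.
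\item The region is $\EE_Y$, and $g$ and $s^\sigma\phi$ are periodic. Either $\sigma=0$ and $\frac12\le a\le1$, or $\sigma=1$ and $-\frac9{20}\le a\le0$.
\end{enumerate}
Then, uniformly in $T$ and $Y$,
\[
\|s^\sigma\phi\|_{X^k_a}\les\|s^{\sigma+2}P\phi\|_{H^k_a}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1: The energy identity.} Let
\[
J^\a=g^{\a\b}\pr_\b\phi\,\pr_t\phi-\tfrac12\de^\a_0\,g^{-1}(d\phi,d\phi),\qquad \mathcal B=\frac{|\pr\phi|^2}s+\frac{|\bar\pr\phi|^2}{|v|}.
\]
We use the weight $\varpi=|v|^{-1-2a}s^b$, where $b=2a+\de<0$ in case 1 and $b=2a+2\sigma>0$ in case 2. We have
\[
\pr_\a J^\a=P\phi\,\pr_t\phi+\pr_\a H^{\a\b}\pr_\b\phi\,\pr_t\phi-\tfrac12(\pr_tH)(d\phi,d\phi).
\]
For $g=m$ one finds $J(dv)=-\frac12|\bar\pr\phi|^2$ and $J(ds)\ge\frac14|\pr\phi|^2$, and hence
\[
\varpi^{-1}J(d\varpi)=\frac{1+2a}{2v}|\bar\pr\phi|^2+\frac bs\,J(ds).
\]
Since $v$ and $b$ have the same sign, this is comparable to $-\mathcal B$ in case 1 and to $\mathcal B$ in case 2.

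For general $g$, we write $d\phi=(\pr_t\phi)dv+\bar\pr\phi$. By \eqref{span}, $\pr_\a H^{\a\b}=(\pr_tH(dv,\cdot))^\b+O(\ep_1/s)$ in $\NN$. Item 1 of Lemma \ref{first} then gives
\begin{align*}
|H(d\phi,d\phi)|+|H(dv,d\phi)\pr_t\phi|&\les\ep_1\big(\rho|\pr\phi|^2+\rho^{\frac12}|\pr\phi||\bar\pr\phi|+|\bar\pr\phi|^2\big)\les\ep_1|v|\mathcal B,\\
|\pr_\a H^{\a\b}\pr_\b\phi\,\pr_t\phi|+|(\pr_tH)(d\phi,d\phi)|&\les\ep_1s^{-1}\big(|\pr\phi|^2+\rho^{-\frac12}|\pr\phi||\bar\pr\phi|\big)\les\ep_1\mathcal B .
\end{align*}
Thus all contributions of $H$ to $\pr_\a(\varpi J^\a)$ are $O(\ep_1\varpi\mathcal B)$.

\medskip\noindent\textbf{Step 2: Integration.} In case 1 we integrate $\pr_\a(\varpi J^\a)$ over $\II_{T'}$, for $T'\le T$. In case 2 we integrate it over the quotient $\EE_Y/\Phi$. There $y$ is a time function, because
\begin{equation}\label{ytime}
r^2g^{-1}(dy,dy)=-2y+y^2+O(\ep_1y)<0 .
\end{equation}
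By the dominant energy property, $J(ds)\ge0$ on $\{s=T'\}$ and $J(dy)\le0$ on $\{y=Y\}$. These are the favourable signs. There is no contribution from $\CC$ or from $O$. Indeed, $\int\varpi\mathcal B$ is finite by assumption, thanks in case 1 to the extra factor $s^\de$. Cutting off on a dyadic layer in $\rho$ or in $s$ produces an error bounded by the integral of $\varpi\mathcal B$ over that layer, which tends to zero. By Cauchy-Schwarz,
\[
\int\varpi\,\mathcal B\les\int\varpi\,s\,|P\phi|^2 .
\]
In case 1, the factor $s^\de$ allows us to sum the right side over the dyadic blocks in $\{s\le T'\}$. Using \eqref{span} and \eqref{hardy}, we obtain in both cases
\begin{equation}\label{order0}
\|s^\sigma\phi\|_{X^0_a}\les\|s^{\sigma+2}P\phi\|_{H^0_a}.
\end{equation}

\noindent\textbf{Step 3: Commutation.} Since $H(dv,dv)\in A^k_1$ in $\NN$, \eqref{span} shows that
\[
H^{\a\b}\pr_\a\pr_\b=s^{-1}\textstyle\sum A\,Z\pr,\qquad \|A\|_{A^k_0}\les\ep_1 .
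\]
The commutators $[Z,\Box_m]$, $[Z,\pr]$ and $[Z,Z']$ are constant combinations of $\Box_m$, of $\pr$ and of $Z$, respectively. Let $|I|\le k$. Then $PZ^I\phi$ is a combination of the $Z^{I'}P\phi$ with $|I'|\le k$, and of terms $Z^{I_1}(s^{-1}A)\,Z^{I_2}\pr\phi$ with $|I_1|,|I_2|\le k$ and $|I_1|+|I_2|\le k+1$. In each such product, one factor is bounded pointwise by \eqref{sob}. Hence
\[
\|s^{\sigma+2}PZ^I\phi\|_{H^0_a}\les\|s^{\sigma+2}P\phi\|_{H^k_a}+\ep_1\|s^\sigma\phi\|_{X^k_a}.
\]
We apply \eqref{order0} to $Z^I\phi$, sum over $I$, and absorb the last term.
\end{proof}

\subsection{Estimates for the reduced equations}
\begin{prop}\label{tensor}
Let $g$ be $(k+1)$--controlled and let $g'=g+e$ be $k$--controlled. Assume that we are in one of the following cases:
\begin{enumerate}
\item The region is $\II_T$, $a=0$, and $W(g')=W(g)$.
\item The region is $\EE_Y$, $a=\frac34$, and $g,g'$ are periodic.
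\end{enumerate}
If $e\in\bH^{k+2}_{a+1}$, then
\[
\|e\|_{\XX^k_a}\les\|s^2(\GG(g')-\GG(g))\|_{\bH^k_a}.
\]
\end{prop}

\begin{proof}
Let $P=g'^{\a\b}\pr_\a\pr_\b$ and $Q=\|s^2Pe\|_{\bH^k_a}$. Proposition \ref{scalar}, applied to the Cartesian components, gives $\|e\|_{X^k_{a-4\de}}\les Q$.

A component of level $j<4$ has the form $c^{\mu\nu}e_{\mu\nu}$, where $c$ depends only on $\theta$ for $|y|\le\frac14$. We have
\[
P(ce)-c\,Pe=2g'^{-1}(dc,de)+(Pc)e .
\]
Near $\CC$, the coefficient of $\pr_te$ on the right is $2H(dv,dc)$, and $H(dv,\cdot)\in A^k_{3/4}$. Hence
\[
\|s^2(P(ce)-c\,Pe)\|_{H^k_{a+1/2-4\de}}\les\|e\|_{X^k_{a-4\de}}\les Q .
\]
A second application of Proposition \ref{scalar} gives $\|e_{(j)}\|_{X^k_{a-j\de}}\les Q$, except when $a=j=0$. In that case we use \eqref{level0} and \eqref{hardy} instead, which bound $\|s\pr_te_{(0)}\|_{H^k_0}$ and $\|e_{(0)}\|_{H_1^k}$ by $CQ$. Since $\frac13\le\frac12-4\de$, we obtain $\|e\|_{\XX^k_a}\les Q$. The result follows from \eqref{diff} by absorption.
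\end{proof}

\begin{prop}\label{gauge}
Let $g$ be periodic and $7$--controlled on $\EE$. If $U$ solves \eqref{prop}, and $sU$ is periodic and belongs to $\bH^8_{3/5}$, then $U=0$.
\end{prop}

\begin{proof}
Let $a=-\frac25$. The first two paragraphs of the previous proof, with $\sigma=1$, give $\|sU\|_{\XX^6_a}\les\|s^3PU\|_{\bH^6_a}$. By \eqref{prop}, $PU$ is a sum of terms of the three types listed in the proof of Proposition \ref{schem}, with $U$ in place of $e$. Hence $\|s^3PU\|_{\bH^6_a}\les\ep_1\|sU\|_{\XX^6_a}$, and $U=0$.
\end{proof}

\section{The interior region (proof of Theorem \ref{M1})}\label{secint}
\subsection{Truncated data}
Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $j\in\mathbb N$, replace $\psi$ by $\chi_1(\tau+j)\psi$ to define $\ga_j$ and $\ka_j$. Let $\zeta_j,\vartheta_j$ solve the corresponding differential equations with $\zeta_j=0$ and $\vartheta_j=1$ for $\tau\le-j$. Define $\gb_j$ by \eqref{back}, and let $E_j=W(\gb_j)$.

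The differential equations are damped. Hence $\gb_j$ satisfies \eqref{backprop} uniformly in $j$, and $\gb_j\to\gb$ in $C^\infty_{\rm loc}(\DD)$. Moreover, $\gb_j=m$ for $r\le e^{-j}$. Until Section \ref{ssecend}, we use Sections \ref{secboot} and \ref{sechyp} with $\gb_j,E_j$ in place of $\gb,E$. We solve towards the past, that is, in the direction of increasing $s$.

\begin{lem}\label{local}
Let $T_0=\frac12e^{-j}$ and $R>0$. On a neighbourhood in $\II\cup\CC$ of $\II_{T_0}\cup(\CC\cap\{r\le R\})$, there is a smooth metric $g$ such that $\Ric(g)=0$, $W(g)=E_j$, $g=m$ on $\II_{T_0}$, and $g=\gb_j$ on $\CC$.
\end{lem}

\begin{proof}
We use the following theorem of Rendall \cite{Ren} and Luk \cite{Luk}. Smooth characteristic data on two null hypersurfaces meeting in a sphere, which satisfy the constraints, have a smooth vacuum development in a one-sided neighbourhood of any compact part of their union. We take Minkowski data on the cone $\{r-t=2T_0\}$. On $\CC$ we take the metric $r^2\ga_j$, with affine structure given by $\nabla_LL=\ka_jr^{-1}L$. The Raychaudhuri constraint is \eqref{n1}. By uniqueness the solution is flat near the first cone, and we attach the Minkowski region $\II\cap\{r-t\le2T_0\}$ to it.

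Along $\CC$, let $V$ be the unit timelike vector normal to the spheres with $g(V,L)=1$. Extend $(r,\theta)$ as constants along the geodesics with initial velocity $V$, and let $v$ be their proper time. In these coordinates, $g$ has the form required in Lemma \ref{null}. By \eqref{n1}--\eqref{n3}, its coefficients $\ka,\zeta,\vartheta$ are $\ka_j,\zeta_j,\vartheta_j$. Thus on $\CC$ we have $g=\gb_j$, and $\pr_v(g-\gb_j)$ is angular and traceless. By \eqref{Wcone}, the associated Cartesian coordinates $\bar x^\mu$ satisfy $\Box_g\bar x^\mu=-E_j^\mu$ on $\CC$.

We now solve the characteristic problem
\[
\Box_gx^\mu=-E^\mu_j(x^0,\dots,x^3),\qquad x^\mu=\bar x^\mu\ \text{ on }\CC\text{ and in the Minkowski region.}
\]
The right side has bounded derivatives in the relevant range of its arguments. So iteration of the linear problem gives a smooth solution near $\CC\cap\{r\le R\}$. On $\CC$, the function $x^\mu-\bar x^\mu$ and its d'Alembertian vanish. Its transversal derivative therefore solves a homogeneous linear differential equation along the generators, and it vanishes as well. Hence the $x^\mu$ are coordinates near $\CC$, and in them $g$ has the required properties.
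\end{proof}

\subsection{Global existence}
\begin{prop}\label{global}
There is a smooth metric $g_j$ on $\II\cup\CC$ with $\Ric(g_j)=0$, $W(g_j)=E_j$ and $\|g_j-\gb_j\|_{\XX_0^n}\les\ep$, uniformly in $j$.
\end{prop}

\begin{proof}
Starting from Lemma \ref{local}, we continue the solution by solving the Cauchy problem for $\GG(g)=0$ from the balls $\{s=T\}$. The gauge condition propagates by \eqref{prop}. By uniqueness in domains of dependence, the solution agrees near $\CC$ with that of Lemma \ref{local}. It can be continued as long as it stays close to $m$ and bounded in $C^2$.

The tensor $e=g-\gb_j$ is smooth and vanishes on $\CC$ and near $O$. By \eqref{Wcone}, $\pr_te(L,L)$ also vanishes on $\CC$. Hence the norms $\bH^{n+2}_1$ and $\XX^n_0$ of $e$ on $\II_T$ are finite, and they depend continuously on $T$.

Assume that $g$ is $n$--controlled on $\II_T$. We apply Proposition \ref{tensor} to the pair $(\gb_j,g)$; the metric $\gb_j$ is trivially controlled to every order. Since $\GG(\gb_j)=\Ric(\gb_j)$, we obtain from \eqref{backprop}
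\[
\|e\|_{\XX^n_0}\les\|s^2\Ric(\gb_j)\|_{\bH^n_0}\les\ep .
\]
Here the component of level $0$ is $O_n(\ep\rho)$, because it vanishes on $\CC$, and the others are $O_n(\ep)$.

This improves the bootstrap assumption. By \eqref{sob}, it also bounds $g$ in $C^2$ away from $\CC$. Near $\CC$ such a bound is given by Lemma \ref{local}. Therefore the solution exists for all $T$.
\end{proof}

\subsection{End of the proof of Theorem \ref{M1}}\label{ssecend}
A subsequence of $g_j$ converges in $C^{n-4}_{\rm loc}(\II)$ to a metric $g$ with $\Ric(g)=0$ and $W(g)=E$. By lower semicontinuity, $\|g-\gb\|_{\XX^n_0}\les\ep$.

Two $n$--controlled solutions of these equations coincide. Indeed, their difference lies in $\bH^n_1$, so it vanishes by Proposition \ref{tensor} with $k=n-2$. Since $\gb$ is periodic and even, $e^{2\Delta}\Phi^*g$ and the reflection of $g$ under $x\mapsto-x$ are such solutions. Hence $g$ is periodic and even, and Theorem \ref{M1} is proved.\qed

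\section{The exterior region (proof of Theorem \ref{M2})}\label{secext}
\subsection{Reflection across the cone}
In this subsection we use the coordinates $(\tau,y,\theta)$, in which $\pr_y=r\pr_t$. The letter $V$ stands for $\pr_\tau$, $y\pr_y$ or a rotation.

\begin{lem}\label{lead}
Let $d=O_k(\ep\rho^{1-4\de})$ on one side of $\CC$ in $\NN$. Then
\begin{align}
r^2\GG(\gb+d)&=\mathcal F\big(\tau,\theta;\,d/y,\,\pr_yd,\,V\pr_yd\big)+O_{k-2}(\ep\rho^{1-12\de}),\label{leadG}\\
r\big(W(\gb+d)-E\big)&=\mathcal F'(\tau,\theta)\,\pr_yd+O_{k-1}(\ep\rho^{1-8\de}).\label{leadW}
\end{align}
Here $\mathcal F$ is polynomial in the arguments after the semicolon, and $\mathcal F'$ is the linear map in \eqref{Wcone}. Both are the same on the two sides of $\CC$.
\end{lem}

\begin{proof}
The quantities $d/y$, $\pr_yd$ and $V\pr_yd$ are $O(\ep\rho^{-4\de})$. In \eqref{red}, the term containing $\pr_y^2d$ is
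\[
(G/y)\,y\pr_y(\pr_yd),\qquad G=r^2g^{-1}(dy,dy).
\]
The coefficient $G$ is a smooth function of $(\tau,y,\theta,d)$ which vanishes at $y=d=0$. By Taylor's formula, $G/y$ is an affine function of $d/y$, with coefficients depending on $(\tau,\theta)$, plus $O(\rho^{1-8\de})$.

The remaining terms are of degree at most two in $\pr_yd$ and its tangential derivatives. Their coefficients are smooth functions of $\tau,\theta,y$, of $d$, and of tangential derivatives of $d$. Setting $y$, $d$ and these derivatives to zero in the coefficients makes an error $O(\ep\rho^{1-12\de})$. The factor $\ep$ appears because every term contains $d$ or a derivative of $\gb$. The same bounds hold after applying the fields $Z$. This proves \eqref{leadG}, and \eqref{leadW} is obtained in the same way.
\end{proof}

Let $\gb+d$ be the solution of Theorem \ref{M1}. For $y>0$ we define, in Cartesian components,
\[
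g^\flat=\gb+d^\flat,\qquad d^\flat(\tau,y,\theta)=-\chi(y)\,d(\tau,-y,\theta).
\]
This metric is periodic, and $\|d^\flat\|_{\XX^n_0}\les\ep$. For $y\le\frac14$, the quantities $d^\flat/y$, $\pr_yd^\flat$ and $V\pr_yd^\flat$ take at $y$ the values that $d/y$, $\pr_yd$ and $V\pr_yd$ take at $-y$. The left sides of \eqref{leadG} and \eqref{leadW} vanish in $\II$. Applying Lemma \ref{lead} on both sides, we obtain on $\EE$
\begin{equation}\label{flaterr}
s^2\GG(g^\flat)=O_{n-5}(\ep\rho^{1-12\de}),\qquad s\big(W(g^\flat)-E\big)=O_{n-5}(\ep\rho^{1-8\de}).
\end{equation}

\subsection{End of the proof of Theorem \ref{M2}}
Let $k=n-15$. For $i\ge1$, we look for a periodic solution of
\[
\GG(g^\flat+e_i)=\chi(iy)\,\GG(g^\flat),\qquad e_i=0\ \text{ for }y\le\frac1{4i}.
\]
By \eqref{ytime}, this is a Cauchy problem for a quasilinear wave system, with time $y$ and compact slices $\mathbb S^1\times\mathbb S^2$. It has a local solution of class $C^{k+2}$, which continues as long as it stays bounded in $C^2$ and \eqref{ytime} holds. While $g^\flat+e_i$ is $k$--controlled on $\EE_Y$, Proposition \ref{tensor} and \eqref{flaterr} give
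\[
\|e_i\|_{\XX^k_{3/4}}\les\|s^2(1-\chi(iy))\GG(g^\flat)\|_{\bH^k_{3/4}}\les\ep ,
\]
because $1-12\de>\frac34$. This improves the bootstrap assumption, so $e_i$ exists on all of $\EE$. A subsequence converges to a periodic tensor $e$ with $\|e\|_{\XX^k_{3/4}}\les\ep$, and $g=g^\flat+e$ solves $\GG(g)=0$.

By \eqref{flaterr} and \eqref{sob}, the one-form $U=g(W(g)-E,\cdot)$ satisfies $sU=O_{k-4}(\ep\rho^{3/4-4\de})$. Hence $sU\in\bH^8_{3/5}$, and $U=0$ by Proposition \ref{gauge}. Thus $W(g)=E$ and $\Ric(g)=0$, which proves Theorem \ref{M2}.\qed

\section{Transport estimates (proof of Theorem \ref{M3})}\label{sectrans}
On both sides of $\CC$ we now have $g=\gb+d$ with $d=O_{n-18}(\ep\rho^{1-4\de})$. The arguments below lose fewer than ten derivatives, and we omit the index of $O$.

\subsection{Removal of the gauge components}
Since $W(g)=E$, \eqref{leadW} gives $\mathcal F'\pr_yd=O(\ep\rho^{1-8\de})$. Integrating from $y=0$, we get $\mathcal F'd=O(\ep\rho^{2-8\de})$. By \eqref{Wcone}, this controls $d_{rr}$, $d_{rA}$ and $\ga^{AB}d_{AB}$. Hence, in $\NN$,
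\[
d=\hat d+dv\otimes\b+\b\otimes dv+O(\ep\rho^{2-8\de}),
\]
where $\hat d$ is angular and $\ga$--traceless, $\b$ is a one-form, and both are $O(\ep\rho^{1-4\de})$. Let
\[
\Xi=\mathrm{id}-\xi,\qquad \xi^\mu=\chi(y)\int_0^v\gb^{\mu\nu}\big|_{v=0}\,\b_\nu\,dv' ,
\]
where the integral is taken at fixed $(r,\theta)$. Then $r^{-1}\xi=O(\ep\rho^{2-4\de})$. The map $\Xi$ is a $C^1$ diffeomorphism of $\DD$ which fixes $\CC$ pointwise and commutes with $\Phi$. In $\II$ it also commutes with $x\mapsto-x$.

The map $\Xi$ changes $y$ by the relative amount $O(\ep\rho^{1-4\de})$. So composition with $\Xi$ preserves the bounds $O(\rho^a)$, and it changes the components of $g$ by $O(\ep\rho^{2-8\de})$. For $|y|\le\frac14$ we have $\pr_\a\xi^\mu=(\pr_\a v)\,\gb^{\mu\nu}\b_\nu+O(\ep\rho^{2-4\de})$, so the Jacobian of $\Xi$ cancels the terms containing $\b$. Renaming $\Xi^*g$ as $g$, we obtain
\begin{equation}\label{hatd}
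g=\gb+\hat d+O(\ep\rho^{3/2})\qquad\text{for }|y|\le\tfrac14 .
\end{equation}
This gives the first assertion of Theorem \ref{M3}.

\subsection{The transport equation for the transversal shear}
\begin{lem}
Define $z_{AB}$ by $\pr_v\hat d_{AB}=rz_{AB}$. For $0<|y|\le\frac14$, in the coordinates $(\tau,y,\theta)$,
\begin{equation}\label{transport}
\mathcal Tz:=\big(D_\tau-(1-\ka)\,y\pr_y+\ka\big)z=\Lambda(\tau,\theta)+O(\rho^{1/4}).
\end{equation}
\end{lem}

\begin{proof}
We compute $\Ric_{AB}$ in the coordinates $(v,r,\theta)$ at a point with $v=v_0\ne0$. The only term containing two $v$--derivatives is $-\frac12g^{vv}\pr_v^2g_{AB}$. By \eqref{back} and \eqref{hatd}, $g^{vv}=2\ka y+O(\rho^{3/2})$. So this term equals $-\ka\,y\pr_yz_{AB}+O(\rho^{1/4})$.

The other terms involve only $g$, $\pr_vg$ and their tangential derivatives, and they are at most quadratic in $\pr_vg=O(\rho^{-4\de})$. We compare them with the same terms, evaluated on $\CC$, for the metric
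\[
\gb+v\,\pr_v\hat d(v_0,r,\theta).
\]
By \eqref{hatd}, the values of $g$ differ by $O(\rho^{1-4\de})$ and those of $\pr_vg$ by $O(\rho^{1/2})$, together with their tangential derivatives. Hence the terms differ by $O(\rho^{1/4})$. All the errors are products of the quantities just listed, so these bounds persist after applying the fields $Z$.

The comparison metric satisfies the assumptions of Lemma \ref{null}, and its coefficient $g^{vv}$ vanishes on $\CC$. In \eqref{n4}, the $\tau$--derivative is taken at fixed $v_0$, so it becomes $D_\tau-y\pr_y$ in the coordinates $(\tau,y,\theta)$. Adding the two contributions and using $\Ric(g)=0$, we obtain \eqref{transport}.
\end{proof}

\subsection{End of the proof of Theorem \ref{M3}}
In this subsection the constants may depend on $\ep$ and $\a$. For $\tau'\le\tau$ and every $\theta$,
\begin{equation}\label{damp}
\exp\Big(-\int_{\tau'}^\tau\ka\Big)\les e^{-\bar\ka(\tau-\tau')},\qquad\bar\ka>0 .
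\end{equation}
Since $D_\tau$ preserves the norm defined by $\ga$, the equation $D_\tau z_0+\ka z_0=\Lambda$ has a unique periodic solution $z_0(\tau,\theta)$. It is smooth, and it does not depend on the side of $\CC$.

Let $0<\a<\bar\ka$. We claim that a periodic tensor $F$ on $0<|y|\le\frac14$ with $|\mathcal TF|\les|y|^\a$ satisfies $|F|\les|y|^\a$. The characteristics of $\mathcal T$ have constant $\theta$ and satisfy $dy/d\tau=-(1-\ka)y$. We follow the one through $(\tau,y,\theta)$ backwards, until it meets $|y|=\frac14$ at a time $\tau_1$. Along it, $|y(\tau')|\le|y|e^{\tau-\tau'}$. Hence, by \eqref{damp},
\[
|F|\les e^{-\bar\ka(\tau-\tau_1)}+\int_{\tau_1}^\tau e^{-\bar\ka(\tau-\tau')}|y|^\a e^{\a(\tau-\tau')}\,d\tau'\les|y|^\a ,
\]
as claimed.

We apply the claim to $z-z_0$ and its derivatives. The field $y\pr_y$ commutes with $\mathcal T$. The commutator of $\mathcal T$ with $\pr_\tau$ or a rotation has the form $c\,y\pr_y+c'$, with smooth periodic coefficients. By induction on the number of derivatives in $(\tau,\theta)$, we get $z-z_0=O_N(\rho^\a)$. Integrating in $v$ and using \eqref{hatd}, we obtain \eqref{normal}. This proves Theorem \ref{M3}.\qed

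\section{The asymptotically flat region (proof of Theorem \ref{M4})}\label{secglob}
\subsection{Truncation of the Cauchy data}
We use the following results of Mao and Tao \cite[Sections 2 and 3]{MT}. Let $H_{\rm b}^{l,\nu}$ be the space with norm $\sum_{i\le l}\|\langle x\rangle^{\nu+i}\pr^if\|_{L^2(\mathbb R^3)}$. We fix $\nu=-\frac34$ and $l=N+15$.
\begin{itemize}
\item There is a linear change of unknowns from $((g_0)_{ij}-\de_{ij},k_0)$ to $(h,\pi)$ which puts the constraint equations in the form
\[
\mathcal P(h,\pi):=(\pr_i\pr_jh^{ij},\pr_i\pi^{ij})=\mathcal Q(h,\pi).
\]
The map $\mathcal Q$ is local, and it is smooth from a neighbourhood of $0$ in $H_{\rm b}^{l,\nu}\times H_{\rm b}^{l-1,\nu+1}$ to $H_{\rm b}^{l-2,\nu+2}$. It vanishes quadratically at $0$.
\item For every convex circular cone, $\mathcal P$ has a bounded right inverse between these spaces, given by convolution with a kernel supported in the cone.
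\end{itemize}

\begin{lem}\label{trunc}
There are vacuum data $(g_0,k_0)$ on $\Sigma_0$, equal for $r\le1$ to the data induced by $g$, such that
\begin{equation}\label{AF}
r^i\big(|\pr^i((g_0)_{ab}-\de_{ab})|+r|\pr^ik_0|\big)\les\ep(1+r)^{-3/4},\qquad i\le N+10 .
\end{equation}
\end{lem}

\begin{proof}
Take a finite partition of unity on $\mathbb S^2$ subordinate to discs of radius $\pi/8$. To each piece of a function supported in $\{r\ge1\}$, apply the right inverse associated with the cone over the corresponding disc. Two vectors $x,x'$ in this cone satisfy $|x+x'|\ge|x|$. Summing, we obtain a bounded right inverse $\mathcal S$ of $\mathcal P$ which preserves the property of being supported in $\{r\ge1\}$.

By Theorem \ref{M2}, the induced data are $O(\ep)$ in scale-invariant $C^l$ norms. Let $\mathsf d_1$ be the corresponding pair $(h,\pi)$, multiplied by a cutoff equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. We look for $\mathsf d_2$, supported in $\{r\ge1\}$, such that
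\[
\mathsf d_2=\mathcal S\big[\mathcal Q(\mathsf d_1+\mathsf d_2)-\mathcal P\mathsf d_1\big].
\]
The bracket vanishes for $r<1$. The right side is a contraction on a ball of radius $C\ep$ in $H_{\rm b}^{l,\nu}\times H_{\rm b}^{l-1,\nu+1}$. Its fixed point gives a solution $\mathsf d_1+\mathsf d_2$ of the constraints, and \eqref{AF} follows from the Sobolev inequality.
\end{proof}

\subsection{Exterior stability}
\begin{thm}[Shen \cite{Shen}]\label{shen}
Consider vacuum data on $\{w\ge w_0\}$ satisfying \eqref{AF}, with $\ep$ smaller than a constant independent of $w_0>0$. Their future development is covered by a double null foliation $w_0\le-u\le\ub<\infty$, with $-u=\ub=w$ initially, and the outgoing cones are complete. Set
\[
g(\nabla u,\nabla\ub)=-\tfrac12\Omega^{-2},\qquad e_3=-2\nabla\ub,\qquad e_4=-2\Omega^2\nabla u,
\]
and let $\eta,\underline\eta$ be the torsion one-forms of this null pair. Then
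\begin{equation}\label{shenest}
|\log2\Omega|\les\ep\log\frac{3\ub}{|u|},\qquad |e_4\log\Omega|\les\frac\ep\ub,\qquad |R_{3434}|+|\eta|^2+|\underline\eta|^2\les\frac\ep{\ub^2}\Big(\frac\ub{|u|}\Big)^{\frac14}.
\end{equation}
\end{thm}

This is the part of the main theorem of \cite{Shen} that we need. Its smallness hypothesis is a scale-invariant bound on the connection and curvature along the initial slice. That bound follows from \eqref{AF}, since the structure equations express the transversal derivatives in terms of the data. Its conclusions are scale invariant as well, which is why $w_0$ is arbitrary. The estimates \eqref{shenest} follow from the bound on the norm $\mathcal O$ of \cite{Shen} and the Sobolev inequality on the spheres.

\subsection{End of the proof of Theorem \ref{M4}}
Let $\MM^+$ be the maximal future development of the data of Lemma \ref{trunc}. It is $C^N$ by the local theory. The past of any point meets $\Sigma_0$ in a compact set, so the point lies in the domain of dependence of some $\{w>w_0\}$. We apply Theorem \ref{shen} for every $w_0>0$. The foliations agree, since they have the same initial values. This gives item 1 and the completeness of the outgoing cones.

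Let $F=\Omega^2e_3\log\Omega$. On $\Sigma_0$, the field $e_3$ is a combination of $e_4$ and a tangential field, and $2\Omega=|\nabla w|^{-1}$. Hence $|F|\les\ep/|u|$ there. The structure equations of the foliation, see \cite[Section 2]{Shen}, give
\[
[e_4,\Omega^2e_3]=2\Omega^2(\underline\eta-\eta)^Ae_A,\qquad e_A\log\Omega=\tfrac12(\eta+\underline\eta)_A,\qquad |e_3e_4\log\Omega|\les|R_{3434}|+|\eta|^2+|\underline\eta|^2 .
\]
Together with \eqref{shenest}, they imply $|e_4F|\les\ep\,\ub^{-3/2}|u|^{-1/2}$. Since $e_4\ub=1$, integration from $\Sigma_0$ along the outgoing generators yields
\[
|F|\les\frac\ep{|u|}\qquad\text{on }\MM^+ .
\]

Along an ingoing generator parametrized by $u$, we have $d\log\Omega/du=F$. The normalized affine velocity of this generator is $\Omega^2(u_0)\,e_3$, and $e_3u=\Omega^{-2}$. Its affine length from $\{u=u_0\}$ is therefore
\[
\int_{u_0}^0\frac{\Omega^2(u)}{\Omega^2(u_0)}\,du\le\int_{u_0}^0\Big(\frac{|u_0|}{|u|}\Big)^{C\ep}du\le2|u_0| ,
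\]
uniformly in $\ub$. This proves Theorem \ref{M4}.\qed

\end{document}
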